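\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\Ci}{C^{\infty}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Anosov diffeomorphisms with many invariant surfaces]
{Anosov diffeomorphisms of the four-torus with infinitely many invariant surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a $\Ci$ Anosov diffeomorphism of $\T^4$ has smooth periodic surfaces in infinitely many homotopy classes if and only if one of its iterates is a finite cover of a product $g\times g$. If the number of classes grows faster than logarithmically, then the diffeomorphism is $\Ci$-conjugate to an automorphism.
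\end{abstract}

\maketitle

\section{Introduction}

An abundance of invariant submanifolds is often a sign that a hyperbolic system is algebraic. The best understood example is the geodesic flow in negative curvature. A closed hyperbolic manifold of dimension at least three with infinitely many closed totally geodesic hypersurfaces is arithmetic. This was proved by Bader, Fisher, Miller and Stover \cite{BFMS}, and in dimension three by Margulis and Mohammadi \cite{MM}. Filip, Fisher and Lowe then showed that a negatively curved analytic metric with this property has constant curvature \cite{FFL}, and Marshall Reber and Terek extended their theorem to magnetic flows \cite{MT}.

In \cite[Section 4.2]{FFL} the authors raise the possibility that every Anosov flow with infinitely many closed invariant submanifolds is algebraic. Taken literally this is not so. Counterexamples were pointed out by Marshall Reber and Terek \cite{MT} and by Zhang \cite{Zh}. These examples leave the following problem.
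\vspace{1em}

{\sl Problem: Which Anosov systems have infinitely many essentially different closed invariant submanifolds? How many are needed to force the system to be algebraic?}
\vspace{1em}

Invariant submanifolds of Anosov systems have been studied one at a time by Hirsch \cite{Hi}, Franks \cite{Fr2}, Ma\~n\'e \cite{Ma} and Zeghib \cite{Ze}. For infinite families we know of no earlier rigidity theorem outside the geometric settings above. The argument of \cite{FFL} rests on the fact that a totally geodesic submanifold solves a differential equation and is determined by one tangent space. Limits of such submanifolds are then again totally geodesic. For a general Anosov system no such equation is given, and it is not clear that a limit of smooth invariant submanifolds is smooth anywhere.

We solve the problem for diffeomorphisms of the four-torus. This is the first torus on which it arises, since an Anosov diffeomorphism of a torus has no closed invariant submanifold of dimension one or of codimension one \cite{Hi}. For the same reason only surfaces have to be considered.

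By a {\em periodic surface} of a diffeomorphism $f$ of $\T^4$ we mean a closed connected embedded $\Ci$ surface $N$ such that $f^q(N)=N$ for some $q\ge1$. Its {\em type} is the image of $\pi_1(N)$ in $\Z^4$. If $f$ is Anosov, then $N$ is a torus and its type is a subgroup of rank two, which records the homotopy class of $N$. It is necessary to count types rather than surfaces. Indeed, every product or skew product over an Anosov diffeomorphism of $\T^2$ has infinitely many periodic fibers.

There is a simple way to obtain infinitely many types. If $g$ is any Anosov diffeomorphism of $\T^2$, then $g\times g$ preserves the graph of every iterate of $g$. Our main theorem says that there is no other way.

\begin{theorem}\label{main}
Let $f$ be a $\Ci$ Anosov diffeomorphism of $\T^4$. Then $f$ has periodic surfaces of infinitely many types if and only if there are an integer $n\ge1$, a $\Ci$ Anosov diffeomorphism $g$ of $\T^2$ and a $\Ci$ finite covering $\Pi:\T^4\to\T^2\times\T^2$ such that
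$$\Pi\circ f^n=(g\times g)\circ\Pi .$$
\end{theorem}

The theorem is global. We do not assume that $f$ is close to an automorphism, that it is analytic or preserves a volume, or that its derivative satisfies any pinching or domination condition.

Define the {\em size} of a type to be its covolume in the plane of $\R^4$ which it spans. Let $\mathcal N_f(R)$ be the number of types of periodic surfaces of $f$ of size at most $R$. For an automorphism $A\times A$ this number grows at least like a power of $R$. The next result answers the second half of the problem.

\begin{corollary}\label{count}
Let $f$ be a $\Ci$ Anosov diffeomorphism of $\T^4$ which is not $\Ci$-conjugate to an automorphism. Then either $\mathcal N_f$ is bounded, or there is $C>1$ such that $C^{-1}\log R\le \mathcal N_f(R)\le C\log R$ for all large $R$.
\end{corollary}

These results apply to Anosov flows with a global cross section diffeomorphic to $\T^4$, because a closed invariant three-manifold meets the section in a finite union of periodic surfaces. If the number of their types grows faster than logarithmically, the flow is a smooth time change of an algebraic one. Example \ref{sharp} shows that this threshold is sharp. There is also a parallel in algebraic dynamics. Medvedev and Scanlon showed that invariant curves of a product of two polynomials come from semiconjugacies between the factors, unless the polynomials come from algebraic groups \cite{MS}. In Theorem \ref{main} the product structure is not given, and has to be found.

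We now describe the ingredients of the proof. The topological conjugacy of $f$ to an automorphism turns the periodic surfaces into flat tori, whose unstable directions accumulate on a line $\ell$. We first show that almost every line parallel to $\ell$ corresponds to a smooth curve. For this we iterate functions which vanish on the surfaces, and use an inequality of Lasota--Yorke type \cite{LY}. Next we show that these curves form a smooth foliation of each unstable leaf. The tool here is the theory of measurable non-stationary normal forms \cite{KS1,Me}, applied to the pull-back of Haar measure. This technique for avoiding pinching assumptions in a global conjugacy problem is due to Fisher, Kalinin and Spatzier \cite{FKS}. Related rigidity results, for strong and weak foliations of a dominated splitting, were obtained by Gogolev and Shi \cite{GS} and by Kalinin and Sadovskaya \cite{KS2}. Finally, the surfaces cross our foliation at smaller and smaller angles. In the limit they carry its transverse structure onto its leaves, and this produces the two equal factors.

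\section{Preliminaries}\label{prelim}

Smooth always means $\Ci$. We write $M$ for the torus on which $f$ acts and $\T=\R^4/\Z^4$ for the torus carrying its linear model. By the theorem of Franks and Manning \cite{Fr1,Man} there are a hyperbolic automorphism $L$ of $\T$ and a homeomorphism $H:\T\to M$, homotopic to the identity, with $f\circ H=H\circ L$. Let $\R^4=E^s\oplus E^u$ be the hyperbolic splitting of $L$, and let $m$ be the Haar measure of $\T$. The map $v\mapsto H(z+v)$ is a homeomorphism of $E^u$ onto the unstable leaf of $f$ through $H(z)$. We denote this leaf by $W(z)$.

\subsection{Periodic surfaces}

We begin with a classical fact.

\begin{lemma}\label{coset}
Let $N$ be a periodic surface with $f^q(N)=N$. Then $f^q|_N$ is Anosov, and $H^{-1}(N)$ is a coset of a two-dimensional subtorus $S$.
\end{lemma}

\begin{proof}
Every nonzero vector tangent to $N$ has an unbounded orbit. By \cite{Ma}, a diffeomorphism with this property is Anosov provided that all its periodic points have the same index. Consider the closed invariant set of points $x\in N$ at which $T_xN$ lies in the stable space of $f$. An iterate of $f^q$ uniformly contracts a neighborhood of this set in $N$, so the set is also open. It is not all of $N$, since a diffeomorphism of $N$ cannot decrease area everywhere. Hence $f^q|_N$ has no sinks. Likewise it has no sources, and so it is Anosov.

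By \cite{Fr1,Ne} there is a homeomorphism $k:\T^2\to N$ conjugating an automorphism $A$ to $f^q|_N$. A lift of $H^{-1}\circ k$ is the sum of a linear map and a periodic function $u$, and $L^qu-u\circ A$ is constant. Since $L^q$ is hyperbolic and $u$ is bounded, $u$ is constant.
\end{proof}

The type of $N$ is $\pi_1(S)$. The tangent plane of $S$ is the sum of two lines $S^u\subset E^u$ and $S^s\subset E^s$, each of which is dense in $S$.

\begin{lemma}\label{scalar}
If $f$ has periodic surfaces of infinitely many types, then $\dim E^u=\dim E^s=2$, and some iterate of $L$ acts on $E^u$ and $E^s$ by scalars $\la>1$ and $\la^{-1}$.
\end{lemma}

\begin{proof}
Different types give different lines $S^u$ and different lines $S^s$. Thus $E^u$ and $E^s$ are planes. An iterate of $L$ preserves three lines in each of them, and so it is scalar on each. Its square has positive eigenvalues and determinant one.
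\end{proof}

From now on we replace $f$ and $L$ by such an iterate. Then every subtorus $S$ as above is $L$-invariant. The number $\la$ is a quadratic irrational, so all $L$-invariant subtori have even dimension. The $L$-orbit of $H^{-1}(N)$ is a finite union $X$ of cosets of $S$, and $L$ is ergodic with respect to the Haar measure of $X$.

\subsection{Affine structures}

For functions $\beta,\beta':\R\to\R$ we write $\beta\doteq\beta'$ if $\beta'=c\beta+d$ with $c\ne0$. A homeomorphism of $\R$ is {\em normalized} if it fixes $0$ and $1$. Each homeomorphism is related by $\doteq$ to exactly one normalized homeomorphism.

In the next definition $X$ is a finite union of cosets of a subtorus in some torus, equipped with Haar measure. We assume that $X$ is invariant under an automorphism $L$, and that $v\ne0$ is a vector tangent to $X$ with $Lv=\la v$.

\begin{definition}
An {\em affine structure along $v$} is a measurable family $(\beta_z)_{z\in X}$ of normalized homeomorphisms of $\R$ such that, for every $s\in\R$ and almost every $z$,
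$$\beta_{z+sv}(t)\doteq\beta_z(t+s),\qquad \beta_{Lz}(\la t)\doteq\beta_z(t)$$
as functions of $t$. It is {\em continuous} if $\beta_z(t)$ is continuous in $(z,t)$, and {\em linear} if $\beta_z=\id$ for all $z$.
\end{definition}

The second relation means that
\begin{equation}\label{cocycle}
\beta_{Lz}(\la t)=a(z)\,\beta_z(t),\qquad\text{where } a(z)=1/\beta_z(\la^{-1})>1 .
\end{equation}
For a continuous structure all these relations hold everywhere, and $a_0\le a(z)\le a_1$ for some constants $a_1\ge a_0>1$.

The main example comes from the non-stationary linearization of one-dimensional leaves \cite{KL}. Each unstable curve of a smooth Anosov diffeomorphism of a surface has a smooth regular parametrization by $\R$, canonical up to affine maps, in which the diffeomorphism is affine. These parametrizations vary continuously in the $\Ci$ topology. If $H(X)$ is the orbit of a periodic surface and $0\ne v\in S^u$, let $\alpha_z(t)$ be the normalized parameter of the point $H(z+tv)$. Then $\alpha$ is a continuous affine structure along $v$. We call it the {\em canonical structure} of $X$.

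\begin{lemma}\label{constant}
If an affine structure does not depend on $z$, then it is linear.
\end{lemma}

\begin{proof}
We have $\beta(t+s)=\beta(s)+c(s)\beta(t)$ with $c(s)>0$. A monotone function is differentiable somewhere. Hence $\beta$ is differentiable everywhere and $\beta'(s)=c(s)\beta'(0)$, so that $\beta'(0)\neq0$. Therefore $\beta(t)=\beta(\la^{-n}t)/\beta(\la^{-n})\to t$.
\end{proof}

\begin{lemma}\label{compare}
Let $H(X)$ be the orbit of a periodic surface, $\alpha$ its canonical structure along $v$, and $\beta$ another affine structure on $X$ along $v$. If $F_z=\beta_z\circ\alpha_z^{-1}$ is $C^1$ near $0$ for a set of $z$ of positive measure, then $\beta=\alpha$ almost everywhere.
\end{lemma}

\begin{proof}
For such $z$ the derivative of $F_z$ is nonzero on some interval. The map $F_{z+sv}$ is obtained from $F_z$ by affine changes of variables which move $\alpha_z(s)$ to $0$. By Fubini's theorem, $F_z'(0)$ exists and is nonzero for a set of $z$ of positive measure. For these $z$ we have
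$$F_{L^nz}(\tau)=F_z(\varepsilon_n\tau)/F_z(\varepsilon_n)\to\tau,\qquad\text{where }\varepsilon_n=\alpha_z(\la^{-n})\to0 .$$
By Poincar\'e recurrence $F_z=\id$ for almost every such $z$. The lemma follows by ergodicity.
\end{proof}

We will use twice the familiar fact that one cannot mark a point on each orbit of a flow which preserves a finite measure.

\begin{lemma}\label{mark}
Let $\phi_s$ be a flow preserving a probability measure, and let $t$ be a real measurable function on a measurable set $E$. Suppose that for every $s$ and almost every $x\in E$ we have $\phi_sx\in E$ and $t(\phi_sx)=t(x)-s$. Then $E$ has measure zero.
\end{lemma}

\begin{proof}
The sets $\{n\le t<n+1\}$, $n\in\Z$, are disjoint and have equal measure.
\end{proof}

\section{Outline of the proof of Theorem \ref{main}}\label{outline}

One implication is immediate. If $\Pi$ and $g$ exist, then the components of the preimage of the graph of $g^j$ are periodic surfaces, and different $j$ give different types.

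For the converse, let $N_i$ be periodic surfaces of pairwise different types. Let $S_i$ be the corresponding subtori, $X_i$ the $L$-orbit of $H^{-1}(N_i)$, and $m_i$ the Haar measure of $X_i$. Since $S_i+S_j=\T$ for $i\ne j$, a nontrivial character of $\T$ is trivial on at most one $S_i$. Hence $m_i\to m$.

Passing to a subsequence, we assume that the lines $S_i^u$ converge to a line $\ell\subset E^u$ and are all different from $\ell$. Fix a linear functional $\xi$ on $E^u$ with kernel $\ell$. Choose $e_i\in S_i^u$ with $\la^{-1}<|e_i|\le1$ such that $\xi(e_i)$ is an integer power of $\la$. Along a further subsequence,
\begin{equation}\label{ei}
\xi(e_i)=\la^{-n_i},\qquad n_i\to\infty,\qquad e_i\to e\in\ell\setminus\{0\}.
\end{equation}
We keep this notation through Section \ref{rescaling}.

Most of the work goes into the following description of the unstable leaves. A family of maps indexed by $z\in\T$ is called {\em uniformly smooth} if the derivatives of each order are bounded, independently of $z$, on a neighborhood of fixed size of the base point. For diffeomorphisms we require this of the inverses as well.

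\begin{proposition}\label{leaves}
After passing to a subsequence, one of the following holds.

\smallskip\noindent
{\rm (L)} The maps $v\mapsto H(z+v)$ are uniformly smooth diffeomorphisms $E^u\to W(z)$.

\smallskip\noindent
{\rm (N)} There are an automorphism $A$ of a two-torus $\B$, a vector $e_\B$ with $Ae_\B=\la e_\B$, a continuous affine structure $\psi$ on $\B$ along $e_\B$, and affine maps $\pi,\pi':\T\to\B$ intertwining $L$ with $A$, such that
\begin{enumerate}
\item $\psi$ is not invariant under any nontrivial translation of $\B$;
\item $(\pi,\pi'):\T\to\B\times\B$ is a finite covering, and $\pi'=A^{n_i}\pi$ on $X_i$;
\item for $v\in E^u$ we have $D\pi(v)=\xi(v)e_\B$ and $D\pi'(v)=\xi'(v)e_\B$ with a functional $\xi'$, and the maps
$$H(z+v)\mapsto\big(\psi_{\pi z}(\xi v),\ \psi_{\pi'z}(\xi'v)\big)$$
are uniformly smooth diffeomorphisms $W(z)\to\R^2$.
\end{enumerate}
\end{proposition}

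Section \ref{estimates} contains the analytic estimates. In Section \ref{curves} we use them to show that $H(z+\ell)$ is smooth near $H(z)$ for almost every $z$. In Section \ref{normal} we see that these curves are algebraic in normal form coordinates. Lemma \ref{mark} then shows that on a typical leaf they are the level sets of a single smooth function. This function is the first coordinate in Proposition \ref{leaves}. In Section \ref{first} we prove that it is uniformly smooth on all leaves, and that it induces the canonical structure on each $X_i$.

It follows that the unstable curves of all the surfaces $N_i$ have uniformly smooth parametrizations. In Section \ref{rescaling} we take their limits to construct the second coordinate. We then apply Proposition \ref{leaves} to both $f$ and $f^{-1}$ and finish with Journ\'e's lemma.

\section{Uniform estimates along unstable leaves}\label{estimates}

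Choose a smooth metric on $M$ adapted to $f$. Let $D(z)$ be the closed disc in $W(z)$ with center $H(z)$ and a small fixed radius $r$. We identify it with a Euclidean disc by the exponential map of the leaf. These charts depend continuously on $z$ in the $\Ci$ topology. In them the maps $f^{-1}:D(Lz)\to D(z)$ are uniformly smooth, and their first derivatives have norm at most $\kappa<1$. Fix $\La_0>0$ with $\|Df\|\le e^{\La_0}$.

For $\varphi\in\Ci(D(z))$ put $f_*\varphi=\varphi\circ f^{-1}\in\Ci(D(Lz))$ and $\|\varphi\|_k=\sum_{j\le k}\sup\|D^j\varphi\|$. The chain rule gives $\|f_*\varphi\|_k\le\kappa^k\|\varphi\|_k+C\|\varphi\|_{k-1}$ with $C=C(k)$. Interpolating the last term between $\|\varphi\|_k$ and $\|\varphi\|_0$, we obtain constants $C_k$ such that
\begin{equation}\label{LY}
\|f_*\varphi\|_0\le\|\varphi\|_0,\qquad
\|f_*\varphi\|_k\le2\kappa^k\|\varphi\|_k+C_k\|\varphi\|_0 .
\end{equation}

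The first two lemmas turn smoothness in the remote past into uniform smoothness.

\begin{lemma}\label{functions}
Let $\varphi_n\in\Ci(D(L^nz))$, $n\le0$, satisfy $\varphi_{n+1}=c_nf_*\varphi_n$, where $|c_n|\le a_1$ and $\|\varphi_n\|_0\le K$. Suppose that $\liminf_{n\to-\infty}\|\varphi_n\|_k<\infty$ for every $k$. Then $\|\varphi_0\|_k$ is bounded in terms of $f$, $k$, $a_1$ and $K$ only.
\end{lemma}

\begin{proof}
For large $k$, \eqref{LY} gives $\|\varphi_{n+1}\|_k\le\frac12\|\varphi_n\|_k+a_1C_kK$.
\end{proof}

\begin{lemma}\label{maps}
Let $\Gamma_n:\R^j\to M$, $n\le0$, be smooth maps with a common modulus of continuity at $0$. Suppose that $\Gamma_{n+1}=f\circ\Gamma_n\circ P_n$, where $P_n$ is linear and $\|P_n\|\le a_0^{-1}<1$. Suppose also that for every $k$ the $C^k$ norms of $\Gamma_n$ on the unit ball are bounded along a subsequence. Then the derivatives of $\Gamma_0$ of any given order are bounded on any given ball in terms of $f$, $j$, $a_0$ and the modulus of continuity only.
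\end{lemma}

\begin{proof}
We use flat coordinates on $M$. Take $k$ so large that $a_0^{-k}\|Df\|\le\frac14$. Given $\eta\in(0,1)$, choose $\rho\le1$ such that $|\Gamma_n-\Gamma_n(0)|\le\eta$ on the ball of radius $\rho$. Let $K_n$ be the supremum of $\|D^k\Gamma_n\|$ on this ball. The Landau--Kolmogorov inequality gives there
$$\|D^l\Gamma_n\|\le C\eta^{1-l/k}(K_n+\eta\rho^{-k})^{l/k},\qquad 1\le l\le k,$$
with $C$ independent of $\eta$ and $\rho$. The derivative $D^k(f\circ\Gamma_n)$ is the sum of $Df\cdot D^k\Gamma_n$ and of terms containing at least two derivatives of $\Gamma_n$, whose orders add up to $k$. Hence
$$K_{n+1}\le\tfrac14K_n+C'\eta\,(K_n+\eta\rho^{-k}),$$
where $C'$ depends only on $f$, $j$ and $k$. Fix $\eta$ with $C'\eta\le\frac14$. Then $K_{n+1}\le\frac12K_n+\rho^{-k}$, and so $K_n\le2\rho^{-k}$ for all $n$. To pass to a larger ball, write $\Gamma_0=f^n\circ\Gamma_{-n}\circ P$ with $\|P\|\le a_0^{-n}$ and a suitable fixed $n$.
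\end{proof}

We also need to iterate a function whose rate of decay is controlled only on average. Put $\La=4\La_0$, and fix $k_0$ with $4\kappa^{k_0}e^\La\le1$. Call $\varphi\in\Ci(D(z))$ {\em tame} if
$$\|\varphi\|_0=1,\qquad \|\varphi\|_k\le2C_ke^\La\ \ (k\ge k_0),\qquad \|f_*^l\varphi\|_0\ge e^{-\La l}\ \ (l\ge0).$$
The pairs $(z,\varphi)$ with $\varphi$ tame form a compact set in the $\Ci$ topology. The last condition says in particular that $|\varphi|$ reaches $e^{-\La l}$ within distance $r\kappa^l$ of the center. Hence a tame function vanishes at $H(z)$ to at most a finite order.

\begin{proposition}\label{tame}
Suppose that the forward orbit of $z\in\T$ equidistributes with respect to a measure $\nu$. Let $\varphi\in\Ci(D(z))$ have nonzero differential at $H(z)$, and let $J\subset\mathbb N$ have lower density at least $3/4$. Let $Z$ be the set of points $z'$ such that, along some sequence $n\to\infty$ in $J$, we have $L^nz\to z'$ and $f_*^n\varphi/\|f_*^n\varphi\|_0$ converges in $\Ci$ to a tame function. Then $Z$ is compact and $\nu(Z)\ge1/4$.
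\end{proposition}

\begin{proof}
Compactness follows from that of the set of tame pairs. Put $s_n=\|f_*^n\varphi\|_0$. The set $f^{-n}D(L^nz)$ contains the disc of radius $re^{-\La_0n}$ about $H(z)$, so $s_n\ge ce^{-\La_0n}$ for some $c>0$. The numbers $d_n=\log(s_n/s_{n+1})$ are nonnegative, and $\sum_{n<T}d_n\le\La_0T+O(1)$.

Call $n\in[0,T]$ {\em good for $T$} if
$$s_{n-l}\le e^{\La l}s_n\quad(0\le l\le n),\qquad s_{n+l}\ge e^{-\La l}s_n\quad(0\le l\le T-n).$$
If one of these conditions fails, then $d$ has average greater than $\La$ on an interval ending, respectively starting, at $n$. By the one-sided maximal inequality, each condition fails for at most $\La^{-1}\sum_{n<T}d_n\le T/4+O(1)$ values of $n$. So at least $T/4-o(T)$ good times lie in $J$.

If $n$ is good and $k\ge k_0$, then \eqref{LY} gives
$$\|f_*^n\varphi\|_k\le(2\kappa^k)^n\|\varphi\|_k+C_k\sum_{l=1}^n(2\kappa^k)^{l-1}s_{n-l}
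\le\Big(2^{-n}\frac{\|\varphi\|_k}{s_0}+2C_ke^\La\Big)s_n .$$
Thus along any sequence of good times with $n\to\infty$ and $T-n\to\infty$, the functions $f_*^n\varphi/s_n$ subconverge to a tame function.

Let $U$ be a closed neighborhood of $Z$. It follows that there is $n_0$, independent of $T$, such that $L^nz\in U$ for every good $n\in J\cap[n_0,T-n_0]$. Hence $\nu(U)\ge1/4$. As $U$ is arbitrary, $\nu(Z)\ge1/4$.
\end{proof}

\section{Smooth limit curves}\label{curves}

The notion of a tame function does not refer to any particular surface. This allows us to let $i$ tend to infinity, although we have no bound on the curvature of $N_i$.

\begin{proposition}\label{arc}
For $m$-almost every $z$ there is $\varepsilon>0$ such that $\{H(z+te):|t|<\varepsilon\}$ is a smooth one-dimensional submanifold of $W(z)$.
\end{proposition}

\begin{proof}
Fix $t_0>0$ such that $H(z+v)\in D(z)$ whenever $v\in E^u$ and $|v|\le t_0$. Take an $m_i$-generic point $z\in X_i$. By Lemma \ref{coset}, $H(z+S_i^u)$ is an unstable curve of a smooth Anosov diffeomorphism of a surface. So some $\varphi\in\Ci(D(z))$ has nonzero differential at $H(z)$ and vanishes at $H(z+te_i)$ for all small $t$. For large $n$ the function $f_*^n\varphi$ vanishes at $H(L^nz+te_i)$ for $|t|\le t_0$.

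Proposition \ref{tame} with $J=\mathbb N$ now gives a compact set $Z_i$ with $m_i(Z_i)\ge1/4$, such that for each $z\in Z_i$ a tame function on $D(z)$ vanishes at $H(z+te_i)$ for $|t|\le t_0$. Put
$$Z=\bigcap_j\overline{\bigcup_{i\ge j}Z_i}.$$
Since $m_i\to m$, we have $m(Z)\ge1/4$. By compactness, for each $z\in Z$ there is a tame function $\varphi$ which vanishes at $H(z+te)$ for $|t|\le t_0$.

Let $j\ge1$ be the smallest order of vanishing of $\varphi$ at the points of a short open subarc containing $H(z)$. It is finite because $\varphi$ is tame. Let $x$ be a point where it is attained. All partial derivatives of $\varphi$ of order $j-1$ vanish on the subarc, and one of them has nonzero differential at $x$. Near $x$ the zero set of this derivative is a smooth curve, and our arc is an open piece of it.

Let $\mathcal R$ be the set of points for which the proposition holds. It is $L$-invariant, and it is measurable since it is the projection of a Borel set of pairs consisting of a point and a defining function. We have shown that for $z\in Z$ the point $z+te$ lies in $\mathcal R$ for an interval of values of $t$. By Fubini's theorem $m(\mathcal R)>0$, and by ergodicity $m(\mathcal R)=1$.
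\end{proof}

\section{Normal forms}\label{normal}

Let $0<\chi_1\le\chi_2$ be the positive Lyapunov exponents of $f$ with respect to the ergodic measure $H_*m$. If $\chi_1=\chi_2$, let $\mathcal G$ be the affine group of $\R^2$. Otherwise put $d=\lfloor\chi_2/\chi_1\rfloor$, and let $\mathcal G$ be the group of maps
$$(x,y)\mapsto(ax+b,\ cy+p(x)),\qquad ac\ne0,\quad p\text{ a polynomial},\quad \deg p\le d .$$
We use the following case of \cite[Theorem 2.5 and Corollary 2.4]{KS1}, applied to $f^{-1}$.

\begin{theorem}[Kalinin--Sadovskaya]\label{NF}
There is a measurable family of smooth diffeomorphisms $\mathcal H_z:W(z)\to\R^2$, defined for $z$ in an invariant set $\Omega$ of full measure, such that $\mathcal H_z(H(z))=0$ and
$$\mathcal H_{Lz}\circ f\circ\mathcal H_z^{-1}\in\mathcal G,\qquad
\mathcal H_{z'}\circ\mathcal H_z^{-1}\in\mathcal G\quad\text{for } z'\in\Omega\cap(z+E^u).$$
If $\chi_1=\chi_2$, the derivative of $\mathcal H_z$ at $H(z)$ is an isometry. Otherwise it takes unit vectors in the Oseledets directions of $\chi_1$ and $\chi_2$ to $(1,0)$ and $(0,1)$.
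\end{theorem}

In the rest of this section we discard sets of measure zero without comment.

\begin{lemma}\label{algebraic}
Put $\mathcal C_z=\mathcal H_z(H(z+\ell))$. One of the following statements holds for almost every $z$.
\begin{enumerate}
\item[(a)] $\chi_1=\chi_2$, and $\mathcal C_z$ is a straight line.
\item[(b)] $\chi_1<\chi_2$, and $\mathcal C_z$ is the line $x=0$.
\item[(c)] $\chi_1<\chi_2$, and $\mathcal C_z$ is the graph of a polynomial $y=P_z(x)$ of degree at most $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The tangent lines at $H(z)$ of the arcs in Proposition \ref{arc} form a measurable $Df$-invariant line field $T$.

Suppose that $\chi_1=\chi_2$. When $z$ is replaced by $L^nz$, the curvature of $\mathcal C_z$ at $0$ is multiplied by the unstable Jacobian of $f^n$ divided by $\|Df^n|_T\|^3$. This factor tends to zero. By Poincar\'e recurrence the curvature at $0$ vanishes.

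If $\chi_1<\chi_2$, then $T$ is one of the two Oseledets directions. If it is the fast one, then $\mathcal C_z$ has a vertical tangent at $0$. If it is the slow one, then $\mathcal C_z$ is near $0$ the graph of a smooth function $P_z$. Writing $f$ in the charts as $(x,y)\mapsto(ax,cy+p(x))$, we get $P_{Lz}(ax)=cP_z(x)+p(x)$. Therefore
$$P_{Lz}^{(d+1)}(0)=c\,a^{-d-1}P_z^{(d+1)}(0).$$
Since $\chi_2<(d+1)\chi_1$, recurrence gives $P_z^{(d+1)}(0)=0$.

In each of the three cases we have found a condition on the jet of the curve at $0$ which is preserved by $\mathcal G$. For almost every $z$ it holds at $z+te$ for almost every $t$. By continuity it holds along an arc of $\mathcal C_z$ around $0$. So this arc lies on a curve $\mathcal C_z'$ of the required form.

Let $\rho(z)>0$ be the supremum of the $\rho$ such that $\mathcal H_z(H(z+te))\in\mathcal C'_z$ for $|t|<\rho$. Then $\rho(Lz)=\la\rho(z)$, so $\rho=\infty$ by recurrence. Both $\mathcal C_z$ and $\mathcal C_z'$ are properly embedded lines, and hence they coincide.
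\end{proof}

\begin{proposition}\label{ae}
For almost every $z$ there are smooth functions $U_z$ and $V_z$ on $W(z)$, depending measurably on $z$, with the following properties. Each relation holds for every $s\in\R$ or $v\in E^u$ and almost every $z$.
\begin{enumerate}
\item The function $\theta_z(t)=U_z(H(z+te))$ is an increasing homeomorphism of $\R$ fixing $0$, and
$$\theta_{z+se}(t)\doteq\theta_z(t+s),\qquad \theta_{Lz}(\la t)=b(z)\theta_z(t),\quad 0<b(z)\le e^{\La_0}.$$
\item The function $V_z$ has no critical points, and $V_z(H(z+v))=\psi_z(\xi v)$ for all $v\in E^u$, where $\psi_z$ is a normalized homeomorphism with
\begin{equation}\label{psi}
\psi_{z+v}(t)\doteq\psi_z(t+\xi v),\qquad\psi_{Lz}(\la t)\doteq\psi_z(t).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We work in the chart $\mathcal H_z$. In cases (a), (b) and (c) of Lemma \ref{algebraic}, let $U_z$ be, respectively, the linear function given by orthogonal projection to $\mathcal C_z$, the coordinate $y$, and the coordinate $x$. We choose the sign so that $\theta_z$ increases. The elements of $\mathcal G$ act affinely on these parameters. Moreover $U_z$ has derivative one along the curve at $H(z)$, so $b(z)=\|Df|_T\|$. This proves (1).

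Let $\mathcal P$ be, respectively, the space of affine functions, the space of affine functions of $x$, and the space of functions $cy+p(x)$ with $\deg p\le d$. It is $\mathcal G$-invariant. So it defines a space of functions on the leaf which does not depend on the chart and is respected by $f$. Up to a scalar there is exactly one nonzero $V_z\in\mathcal P$ which vanishes on $\mathcal C_z$. It has no critical points, it takes all real values, and its level sets are properly embedded lines. By uniqueness, $V_{z+se}$ and $V_{Lz}\circ f$ are multiples of $V_z$.

Fix $v\in E^u$. We claim that $V_z$ is constant on $H(z+v+\ell)$ for almost every $z$. By Lemma \ref{algebraic} at the point $z+v$, there is a real polynomial $Q_z$ with
$$V_z(H(z+v+te))=Q_z(\theta_{z+v}(t)).$$
Let $E$ be the set of $z$ for which $Q_z$ is not constant. For $z\in E$ define $t(z)$ by requiring $\theta_{z+v}(t(z))$ to be the mean of the complex roots of $Q_z$. Replacing $z$ by $z+se$ multiplies the function $V_z$ by a scalar and changes the parameter on the curve $H(z+v+\ell)$ by an affine map. Neither operation moves the point $z+v+t(z)e$. Hence $t(z+se)=t(z)-s$, and $m(E)=0$ by Lemma \ref{mark}. This proves the claim.

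Applying the claim to a countable dense set of vectors $v$, we see that $V_z(H(z+v))=\psi_z(\xi v)$ for all $v$, with a continuous surjective function $\psi_z$. A level set of $V_z$ cannot contain two disjoint properly embedded lines, so $\psi_z$ is injective. We scale $V_z$ so that $\psi_z(1)=1$. The function $V_z-\psi_z(\xi v)$ belongs to $\mathcal P$ and vanishes on $H(z+v+\ell)$, so it is a multiple of $V_{z+v}$. This gives the first relation in \eqref{psi}. The second holds because $V_{Lz}\circ f$ is a multiple of $V_z$.
\end{proof}

\section{The first coordinate}\label{first}

So far $\psi$ is only measurable, and it tells us nothing about the sets $X_i$, which have measure zero. In this section we remove this defect. Let $\T_\ell$ be the closure of $\ell$ in $\T$. It is an invariant subtorus, so its dimension is two or four.

\begin{proposition}\label{uniform}
After a change on a set of measure zero, $\psi_z(t)$ is continuous in $(z,t)$ and depends on $z$ only modulo $\T_\ell$. Moreover:
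\begin{enumerate}
\item the functions $V_z(H(z+v))=\psi_z(\xi v)$, $z\in\T$, are uniformly smooth;
\item for every $i$, the restriction of $\psi$ to $X_i$ is the canonical structure along $\la^{n_i}e_i$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{psi}, the measurable map $z\mapsto\psi_z$ is invariant under translations along $\ell$, and hence under $\T_\ell$. If $\T_\ell=\T$, it is constant almost everywhere, and the first assertion holds.

Suppose that $\dim\T_\ell=2$. Let $\pi:\T\to\T/\T_\ell$ be the projection and $A$ the induced automorphism. We regard $\psi$ as a measurable function on the quotient. Since $S_1^u\ne\ell$, each component of $X_1$ finitely covers $\T/\T_\ell$. In particular $\pi_*m_1$ is Haar measure, and $z\mapsto\psi_{\pi z}$ is an affine structure on $X_1$ along $\la^{n_1}e_1$. We will show that it is the canonical one.

By Lusin's theorem, $\psi$ is continuous on a compact set $\mathcal K\subset\T/\T_\ell$ of measure at least $3/4$, for the topology of locally uniform convergence. Choose an $m$-typical point $z$ and an $m_1$-generic point $z_1\in X_1$ with $\pi z_1=\pi z$. We may assume that $J=\{n:A^n\pi z\in\mathcal K\}$ has density at least $3/4$. The tangent plane of $\T_\ell$ is the sum of $\ell$ and a line in $E^s$. Since $z-z_1\in\T_\ell$, there is a point
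$$y\in(z+\ell)\cap(z_1+E^s).$$
The forward orbit of $y$ approaches $X_1$ and equidistributes with respect to $m_1$. The restriction $\varphi$ of $V_z$ to $D(y)$ is smooth and has no critical points. By \eqref{psi}, $f_*^n\varphi$ is a multiple of the function $H(L^ny+v)\mapsto\psi_{A^n\pi z}(\xi v)$.

Apply Proposition \ref{tame} to $y$, $\varphi$ and $J$, and use the continuity of $\psi$ on $\mathcal K$ to identify the limits. We find that $H(z'+v)\mapsto\psi_{\pi z'}(\xi v)$ is smooth on $D(z')$ for a set of $z'\in X_1$ of measure at least $1/4$. Restricting this function to the unstable curve of $H(X_1)$, we see that $\psi_{\pi z'}\circ\alpha_{z'}^{-1}$ is smooth near $0$. By Lemma \ref{compare}, $\psi_{\pi z'}=\alpha_{z'}$ for $m_1$-almost every $z'$. On a component of $X_1$ the continuous family $\alpha$ is therefore invariant under the deck group of $\pi$. It descends to a continuous version of $\psi$.

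In both cases \eqref{psi} now holds everywhere. We have $V_{Lz}=a(z)f_*V_z$ with $a$ as in \eqref{cocycle}, and both $a(z)$ and $\|V_z\|_0$ are bounded. For almost every $z$ the norms $\|V_{L^{-n}z}\|_k$ are finite, and by recurrence they are bounded along a subsequence. Lemma \ref{functions} bounds $\|V_z\|_k$ by a constant for almost every $z$. By continuity and the Arzel\`a--Ascoli theorem the same bounds hold for all $z$. This proves (1). Assertion (2) follows from (1) and Lemma \ref{compare}.
\end{proof}

\section{Rescaling argument}\label{rescaling}

We now construct the second coordinate and complete the proofs of Proposition \ref{leaves} and Theorem \ref{main}.

\begin{lemma}\label{limit}
Suppose that $z_i\in X_i$, and that $z_i\to z$ and $L^{n_i}z_i\to w$ along a subsequence. Then the formula
$$\gamma_{z,w}(\psi_w(t))=H(z+te)$$
defines a smooth map $\gamma_{z,w}:\R\to W(z)$. Its derivatives are bounded on compact sets independently of $z$ and $w$.
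\end{lemma}

\begin{proof}
For $y\in X_i$ define $\gamma^i_y$ by $\gamma^i_y(\psi_{L^{n_i}y}(t))=H(y+te_i)$. By \eqref{ei} and \eqref{psi} we have $\psi_{L^{n_i}y}(t)\doteq\psi_y(\xi(te_i))$. So by Proposition \ref{uniform}(2), $\gamma^i_y$ is the canonical parametrization of an unstable curve of $H(X_i)$. For fixed $i$ these maps are uniformly smooth. By \eqref{cocycle},
$$\gamma^i_{Ly}(\tau)=f\big(\gamma^i_y(\tau/a(L^{n_i}y))\big).$$
Since $\psi$ is continuous, $a\ge a_0>1$, and the maps $\gamma^i_y$ have a modulus of continuity at $0$ which is independent of $i$ and $y$. Lemma \ref{maps} gives bounds on their derivatives which are independent of $i$. Finally, $\gamma^i_{z_i}\to\gamma_{z,w}$ uniformly on compact sets.
\end{proof}

If $\psi_z$ does not depend on $z$, then it is linear by Lemma \ref{constant}. We call this the {\em linear case}.

Otherwise we are in the {\em nonlinear case}. The translations of $\T$ which preserve $\psi$ then form a proper closed $L$-invariant subgroup $\Sigma$ containing $\T_\ell$. Thus $\B=\T/\Sigma$ is a two-torus. From now on $\pi$ denotes the projection to $\B$ and $A$ the induced automorphism. Define $e_\B$ by $D\pi(v)=\xi(v)e_\B$ for $v\in E^u$. Then $\psi$ is a continuous affine structure on $\B$ along $e_\B$, and no nontrivial translation of $\B$ preserves it.

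\begin{lemma}\label{second}
In the nonlinear case, after passing to a subsequence, there is an affine map $\pi':\T\to\B$ such that $\pi'L=A\pi'$, $D\pi'(e)=e_\B$, and $\pi'=A^{n_i}\pi$ on $X_i$.
\end{lemma}

\begin{proof}
Consider the subtori $G_i=\{(z,A^{n_i}\pi z):z\in S_i\}$ of $\T\times\B$. By a diagonal argument we may assume that each character of $\T\times\B$ is trivial either on all but finitely many $G_i$ or on only finitely many. Let $G$ be the common kernel of the characters of the first kind. These characters form a finitely generated group, so $G_i\subset G$ for large $i$. The Haar measures of $G_i$ converge to that of $G$. Hence $G$ projects onto both $\T$ and $\B$. By \eqref{ei} the vector $(e_i,e_\B)$ is tangent to $G_i$, and so $(e,e_\B)$ is tangent to $G$.

Let $Y\subset\T\times\B$ be the set of all limit points of sequences $(z_i,A^{n_i}\pi z_i)$ with $z_i\in X_i$. It is a nonempty union of cosets of $G$, and $(L\times A)Y=Y$. For $(z,w)\in Y$, Lemma \ref{limit} provides a smooth curve $\gamma_{z,w}$. For almost every $z$, and every $w$ with $(z,w)\in Y$, the function
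$$Q_{z,w}=\theta_z\circ\psi_w^{-1}=U_z\circ\gamma_{z,w}$$
is therefore smooth.

We claim that it is a polynomial. By \eqref{cocycle} and Proposition \ref{ae}(1),
$$Q_{z,w}(\tau)=b_n\,Q_{L^{-n}z,A^{-n}w}(\varepsilon_n\tau),\qquad 0<b_n\le e^{\La_0n},\quad 0<\varepsilon_n\le a_0^{-n}.$$
Fix $k$ with $a_0^k>e^{\La_0}$. By recurrence, the norms $\|U_{L^{-n}z}\|_k$ are bounded along a subsequence. The curves $\gamma$ are uniformly smooth. Differentiating $k$ times and letting $n\to\infty$ along this subsequence, we get $Q_{z,w}^{(k)}=0$.

Now fix a coset of $G$ in $Y$. The flow $(z,w)\mapsto(z+se,w+se_\B)$ preserves its Haar measure, and this measure projects to $m$. Along the flow, $Q_{z,w}$ changes only by affine maps of the source and the target. Where $\deg Q_{z,w}\ge2$, define $t(z,w)$ by requiring $\psi_w(t(z,w))$ to be the mean of the complex roots of $Q_{z,w}'$. This function satisfies the hypothesis of Lemma \ref{mark}. Hence $Q_{z,w}$ has degree one almost everywhere, that is,
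\begin{equation}\label{equal}
\psi_w\doteq\theta_z\quad\text{for almost every $(z,w)$ in each coset of $G$ in $Y$.}
\end{equation}

Suppose that $(z,w)$ and $(z,w+c)$ both lie in $Y$. Their cosets differ by the translation $(0,c)$. Applying \eqref{equal} to both, we see that translation by $c$ preserves $\psi$ almost everywhere on $\B$, and hence everywhere. So $c=0$. Since each coset of $G$ projects onto $\T$, it follows that $Y$ is a single coset and is the graph of an affine map $\pi'$. The invariance of $Y$ gives $\pi'L=A\pi'$, and $D\pi'(e)=e_\B$ because $(e,e_\B)$ is tangent to $G$.

Finally, the set $(A^{n_i}\pi-\pi')(X_i)\subset\B$ is $A$-invariant. By the definition of $Y$ it lies in any given neighborhood of $0$ when $i$ is large. Since $A$ is hyperbolic, it equals $\{0\}$ for large $i$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{leaves}]
In the nonlinear case put $\psi'_z=\psi_{\pi'z}$, and define $\xi'$ by $D\pi'(v)=\xi'(v)e_\B$. In the linear case put $\psi'_z=\id$, and let $\xi'$ be any functional on $E^u$ with $\xi'(e)=1$. In both cases $\xi(e)=0$ and $\xi'(e)=1$, so $\xi$ and $\xi'$ are independent. In the nonlinear case it follows that $(\pi,\pi')$ is a finite covering, because a nontrivial invariant subtorus has an unstable direction.

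Put $V'_z(H(z+v))=\psi'_z(\xi'v)$. Then $\Phi_z=(V_z,V_z'):W(z)\to\R^2$ is a homeomorphism. A change of the base point within the leaf changes each of its components by an affine map. It remains to show that the $\Phi_z$ are uniformly smooth diffeomorphisms. We know two facts about $V'$.

\smallskip
(i) The maps $\gamma_z$ given by $\gamma_z(\psi'_z(t))=H(z+te)$ are uniformly smooth, and hence depend continuously on $z$ in the $\Ci$ topology. This follows from Lemmas \ref{limit} and \ref{second}, since the sets $X_i$ become dense.

(ii) For large $i$ and $z\in X_i$, the function $V'_z$ is a nonzero multiple of $V_z$ on $H(z+S_i^u)$. This is clear in the linear case, and otherwise it follows from $\pi'=A^{n_i}\pi$.
\smallskip

The set of $z$ for which $\gamma_z$ has nonzero derivative at $0$ is open and nonempty. It therefore contains a periodic point $p\in X_i$ for some large $i$. Let $q$ be the period of $p$, and put $\Gamma=\Phi_p^{-1}$. The map $f^q$ multiplies each of $V_p$ and $V_p'$ by a constant. By (ii) these constants are equal, say to $\sigma>1$. Thus
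$$f^q(\Gamma(s,\tau))=\Gamma(\sigma s,\sigma\tau).$$
By (ii) and Proposition \ref{uniform}(2), there is $c$ such that $s\mapsto\Gamma(s,cs)$ is a smooth parametrization of $H(p+S_i^u)$. By (i), the derivative $\partial_\tau\Gamma$ exists, is continuous on $\R^2$ and is nonzero at the origin. These two curves give eigenvectors of $Df^q$ at $H(p)$ with eigenvalue $\sigma$. They are independent, because $dV_p$ equals one on the first and zero on the second. So $Df^q=\sigma\cdot\id$ on the unstable space at $H(p)$.

By Sternberg's theorem \cite{St} there is a smooth chart $W(p)\to\R^2$ in which $f^q$ is multiplication by $\sigma$. In this chart $\Gamma$ commutes with multiplication by $\sigma$. The continuous function $\partial_\tau\Gamma$ is then invariant under this multiplication, so it is constant. For the same reason $\Gamma(s,cs)$ is linear in $s$. Therefore
$$\Gamma(s,\tau)=\Gamma(s,cs)+(\tau-cs)\,\partial_\tau\Gamma$$
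is linear, and $\Phi_p$ is a smooth diffeomorphism.

Let $z\in p+E^u$. Then $L^{-qn}z\to p$, and $\Phi_{L^{-qn}z}$ differs from $\Phi_p$ by an affine map which tends to the identity. So Lemma \ref{functions} applies to the functions $V'_{L^nz}$, $n\le0$. Lemma \ref{maps} applies to the maps $\Phi_{L^nz}^{-1}$, with diagonal matrices $P_n$ given by \eqref{cocycle}. The resulting bounds do not depend on $z$. Since $p+E^u$ is dense in $\T$, they hold for all $z$. We obtain (L) in the linear case and (N) in the nonlinear case.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
We use Journ\'e's lemma \cite{J}: a function which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth. Apply Proposition \ref{leaves} to $f$, and then to $f^{-1}$ and the resulting subsequence of surfaces.

Suppose that (L) holds both times. Then $H$ is a smooth diffeomorphism by Journ\'e's lemma. The map $L$ makes $\Q^4$ a two-dimensional vector space over $\Q(\la)$, so $\Z^4$ has finite index in a free $\Z[\la]$-module of rank two. Hence $L$ finitely covers $A\times A$, where $A$ is the automorphism of $\T^2$ given by multiplication by $\la$ on $\Z[\la]$. The theorem holds in this case.

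In the other cases we claim that there is a single set of data $\B,A,\pi,\pi'$ as follows. The torus $\B$ has continuous affine structures $\psi^u$ for $A$ and $\psi^s$ for $A^{-1}$, and their pull-backs by $\pi$ and $\pi'$ give uniformly smooth coordinates on the unstable and on the stable leaves of $f$. Moreover $\pi$ is a finite covering on the cosets of $S_i$. The last property is automatic from (N)(2). If (N) holds for just one of $f$ and $f^{-1}$, we take the data which it provides and let the remaining structure be linear.

Suppose that (N) holds for both. Denote the data for $f^{-1}$ by $\tilde\B,\tilde A^{-1},\tilde\pi,\tilde\pi'$ and $\tilde n_i$. On $X_i$ we have
\begin{equation}\label{both}
\pi'=A^{n_i}\pi,\qquad\tilde\pi=\tilde A^{\tilde n_i}\tilde\pi' .
\end{equation}
So the limit of the lines $S_i^u$ lies in the kernels of both $D\pi$ and $D\tilde\pi'$. These kernels are tangent to invariant two-tori, and hence they coincide. In the same way, the lines $S_i^s$ show that $D\pi'$ and $D\tilde\pi$ have the same kernel. Viewed as functionals on $E^u$, the maps $D\tilde\pi'$ and $D\tilde\pi$ are thus fixed nonzero multiples of $D\pi$ and $D\pi'$. Restricting \eqref{both} to $S_i^u$, we see that $j=n_i-\tilde n_i$ does not depend on $i$.

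The maps $\hat\pi=(\pi,\tilde\pi')$ and $\hat\pi'=(\pi',\tilde A^j\tilde\pi)$ from $\T$ to $\B\times\tilde\B$ have rank two. The image of each is invariant under $A\times\tilde A$ and is already the image of $X_i$. Since $\hat\pi'=(A\times\tilde A)^{n_i}\hat\pi$ on $X_i$, the two images coincide. This common image is a two-torus, in which we take the fixed point $\hat\pi(0)$ as origin. It finitely covers both $\B$ and $\tilde\B$, and we pull the two affine structures back to it. With $\hat\pi$ and $\hat\pi'$ in place of $\pi$ and $\pi'$, the claim is proved.

Fix a surface $N=N_i$ of the final subsequence, and let $f^n(N)=N$. By Lemma \ref{compare}, the covering $\pi\circ H^{-1}:N\to\B$ pulls $\psi^u$ and $\psi^s$ back to the canonical structures of $N$. Its deck transformations are therefore affine in the canonical parameters of the stable and unstable curves. By Journ\'e's lemma they are smooth. So $\B$ inherits a smooth structure from $N$, in which $g=A^n$ is a smooth Anosov diffeomorphism with canonical structures $\psi^u$ and $\psi^s$. With this structure $\B$ is diffeomorphic to $\T^2$.

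Put $\Pi=(\pi,\pi')\circ H^{-1}$. Then $\Pi\circ f^n=(g\times g)\circ\Pi$. By the claim, $\Pi$ maps the stable and unstable leaves of $f$ onto those of $g\times g$ by uniformly smooth diffeomorphisms. By Journ\'e's lemma $\Pi$ is smooth, and its derivative is invertible everywhere. Hence $\Pi$ is a smooth finite covering.
\end{proof}

\section{Counting and examples}\label{examples}

\begin{proof}[Proof of Corollary \ref{count}]
Suppose that $\mathcal N_f$ is unbounded. By Theorem \ref{main}, the preimages of the graphs of $g^j$ give different types, whose sizes grow at most exponentially in $j$. This proves the lower bound.

Since $H$ is not a smooth diffeomorphism, alternative (N) of Proposition \ref{leaves} holds for $f$ or for $f^{-1}$, say for $f$. Let $\pi_0$ and $\pi_0'$ be the linear parts of $\pi$ and $\pi'$. Consider any periodic surface $H(z_0+S)$. Leaving aside two types, we may assume that both $\pi_0$ and $\pi_0'$ map $S$ onto $\B$. Fix a nonzero $v\in S^u$. By (N)(3) and Lemma \ref{compare},
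$$\psi_{\pi z}(\xi(v)t)\doteq\alpha_z(t)\doteq\psi_{\pi'z}(\xi'(v)t)\qquad\text{for all }z\in z_0+S .$$
If $k\in S$ and $\pi_0k=0$, it follows that translation by $\pi_0'k$ preserves $\psi$. By (N)(1) we get $\pi_0'k=0$. By symmetry, $\pi_0$ and $\pi_0'$ have the same kernel in $S$. Therefore $\pi_0'=P\pi_0$ on $S$, where $P$ is an automorphism of $\B$ which commutes with $A$.

The fixed covering $(\pi_0,\pi_0')$ maps $S$ onto the graph of $P$. So $P$ determines $S$, and the size of the type is comparable to the area of this graph. Since $|\det P|=1$, that area is comparable to $\|P\|$. The powers of $A$ have finite index in the centralizer of $A$ in $GL(2,\Z)$. Hence only $O(\log R)$ such automorphisms $P$ have norm at most $R$.
\end{proof}

We close with two examples. The first shows that the logarithmic case of the corollary occurs, and the second that infinitely many surfaces of one type do not suffice in Theorem \ref{main}.

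\begin{example}\label{sharp}
Let $g$ be an Anosov diffeomorphism of $\T^2$ with two periodic points whose unstable exponents differ. It may be chosen analytic and area preserving. Then $g\times g$ is not $C^1$-conjugate to an automorphism. Its suspension flow preserves the suspensions of the graphs of $g^j$. These three-manifolds are analytic, have pairwise different types, and become dense as $j\to\infty$.
\end{example}

\begin{example}
Compare \cite{MT}. Let $A_1$ and $A_2$ be hyperbolic automorphisms of $\T^2$ with different entropies, and let $K\subset\T^2$ be a horseshoe for $A_1$. Perturb $A_1\times A_2$ in any $C^1$-small way outside $K\times\T^2$. The fibers over the periodic points of $K$ remain periodic surfaces. However, no iterate of the perturbed map covers a product $g\times g$, since its action on homology has four eigenvalues of different moduli.
\end{example}

Our proof uses the smoothness of the surfaces to all orders, and it uses the fact that their unstable curves are also hypersurfaces in the unstable leaves. It does not cover submanifolds of class $C^1$, which are allowed in \cite{FFL}, or tori of higher dimension.

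\end{document}
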